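\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand\pd{\partial}
\newcommand\R{\mathbb{R}}
\newcommand\ep{\epsilon}
\newcommand\om{\omega}
\newcommand\cl{\mathcal{L}}
\newcommand\cD{\mathcal{D}}
\newcommand\cM{\mathcal{M}}
\newcommand\cW{\mathcal{W}}
\newcommand\av[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Breakdown of the Prandtl equations around a shear flow]
{Breakdown of the Prandtl equations in arbitrarily short time around a non-monotonic shear flow with general decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B44, 35Q35, 76D10, 76D03}
\keywords{Prandtl equations, finite time breakdown, nonlinear instability, shear flow, critical layer, Lyapunov functional.}

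\begin{abstract}
The Prandtl equations linearized around a shear flow with a non-degenerate critical point are ill-posed \cite{GD}, whatever the decay of the shear flow \cite{LY}. We prove that in the nonlinear equations this instability does not saturate. For an open set of perturbations with period $2\pi/k$ and size $\ep$, which contains analytic ones, no Lipschitz solution of that period exists beyond the time $Ck^{-1/2}\log(1/\ep)$. Hence every non-monotonic shear flow is a $C^\infty$ limit of tangentially analytic data whose lifespans tend to zero. For profiles with one critical point and an exponential tail, the limit holds in every Gevrey class of order greater than two. The proof rests on an exact indefinite Lyapunov functional, built from the Legendre transform of the shear flow, and on a priori estimates for the level sets of the tangential velocity.
\end{abstract}

\maketitle

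\section{Introduction and main results}

The theory of Prandtl's boundary layer equations depends on whether the tangential velocity is monotonic in the normal variable. Monotonic data give local solutions of finite regularity \cite{OS,AWXY,MW}, and global ones when the outer flow is constant \cite{XZ,JLY}. Without monotonicity, local solutions are known for analytic data \cite{SC} and for Gevrey data up to order two \cite{GM,LiY,DG}.

The obstruction was identified by G\'erard-Varet and Dormy \cite{GD}. Near a non-degenerate critical point of a shear flow, linear perturbations of tangential frequency $k$ grow at a rate of order $\sqrt k$. Liu and Yang \cite{LY} removed the assumption of exponential decay from this result. De Anna and Kortum \cite{DK2} recently found Gevrey 4 data for which the linearized problem around a locally quadratic profile has no solution. For the nonlinear equations, the instability is known to exclude Lipschitz dependence on the data \cite{GN,GuN}.

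These results do not say what becomes of the instability once it is nonlinear. This happens at the small amplitude $k^{-1/2}$, in a layer of width $k^{-1/4}$, so one might expect it to saturate and leave a smooth flow close to the shear. We show that it destroys the solution.

As in \cite{GD,LY}, we take a constant outer flow $U_0\in\R$ and consider, for $x\in\R$ and $y>0$,
\begin{equation}\label{pr}
\begin{cases}
\pd_tu+u\pd_xu+v\pd_yu-\pd_y^2u=0,\qquad \pd_xu+\pd_yv=0,\\
(u,v)|_{y=0}=0,\qquad \lim\limits_{y\to+\infty}u=U_0,\qquad u|_{t=0}=u_0.
\end{cases}
\end{equation}
A shear flow $(u_s(t,y),0)$ is given by the bounded solution of
\[
\pd_tu_s=\pd_y^2u_s,\qquad u_s|_{y=0}=0,\qquad u_s|_{t=0}=U_s .
\]
We impose no rate of decay and assume only that
\begin{equation}\label{A}
U_s\in C^\infty([0,\infty))\ \text{has bounded derivatives},\quad U_s(0)=0,\quad \lim_{y\to+\infty}U_s=U_0 .
\end{equation}

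A \emph{Lipschitz solution} on $[0,T]$ is a locally Lipschitz function $u$ on $[0,T]\times\R\times[0,\infty)$ which satisfies \eqref{pr} in the sense of distributions, with $v=-\int_0^y\pd_xu$, and for which $u\to U_0$ and $\pd_yu\to0$ as $y\to+\infty$, uniformly in $(t,x)$. The equation gives $\pd_y^2u\in L^\infty_{loc}$, so $\pd_yu$ is continuous. No bound on the Lipschitz constant is prescribed. If $u_0$ has period $2\pi/k$ in $x$, its lifespan $T_k(u_0)$ is the supremum of the $T$ for which a Lipschitz solution with this period exists on $[0,T]$. It is zero if there is no such solution.

Let $a>0$ be a non-degenerate critical point of $U_s$. By the symmetry $(x,u)\mapsto(-x,-u)$ we may assume $U_s''(a)<0$. Fix a compact interval $I\subset(0,\infty)$ with $a$ in its interior, and $\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $I$. Let $\varphi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
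\[
\Phi_k(y)=K\psi(y)-k^{1/4}\varphi\big(k^{1/4}(y-a)\big)\,U_s'(y),
\]
where $K$ is a large constant, independent of $k$, fixed in the proof.

\begin{theorem}\label{thm1}
Assume \eqref{A}, $U_s'(a)=0$ and $U_s''(a)<0$. Let $0<\theta<\frac14$. There are $\eta,C,k_0>0$ with the following property. Let $k\ge k_0$ and $\exp(-k^\theta)\le\ep\le k^{-2}$. If $u_0$ has period $2\pi/k$ and, for every $x$,
\begin{equation}\label{data}
\|u_0-U_s\|_{W^{1,\infty}_y(\R^+)}\le\eta,\qquad
\|u_0-U_s-\ep\cos(kx)\Phi_k\|_{W^{2,\infty}_y(I)}\le\ep/k,
\end{equation}
then
\begin{equation}\label{life}
T_k(u_0)\le\frac{C}{\sqrt k}\log\frac1\ep .
\end{equation}
\end{theorem}

With information on the whole profile, $\ep$ can be lowered to the Gevrey 2 scale.

\begin{theorem}\label{thm2}
Assume in addition that the odd extension of $U_s$ is smooth, that $U_s'>0$ on $[0,a)$ and $U_s'<0$ on $(a,\infty)$, and that for large $y$
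\begin{equation}\label{B}
|U_s'|+|U_s''|+|U_s'''|\le C(U_s-U_0)\le C'|U_s'| .
\end{equation}
Then there is $c>0$ such that \eqref{life} holds for $u_0=U_s+\ep\cos(kx)\Phi_k$ whenever $k$ is large and $\exp(-c\sqrt k)\le\ep\le k^{-2}$.
\end{theorem}

An example is $U_s=U_0\tanh y+\sinh y/\cosh^2y$ with $U_0\ge0$. To state some consequences, for $f=\sum_n f_n(y)e^{inx}$ set
\[
\|f\|_{s,\tau,l}=\sum_ne^{\tau|n|^{1/s}}\|f_n\|_{W^{l,\infty}} .
\]

\begin{corollary}\label{cor}
In each case below there are integers $k_j\to\infty$ and data $u_0^j$, which are trigonometric polynomials in $x$ of period $2\pi/k_j$, with the stated properties.
\begin{enumerate}
\item Let $U_s$ satisfy \eqref{A} and have a critical point in $(0,\infty)$, possibly degenerate. Let $s>4$. Then $u_0^j=U_s$ for $y$ outside a fixed compact set, $\|u_0^j-U_s\|_{s,\tau,l}\to0$ for all $\tau,l$, and $T_{k_j}(u_0^j)\to0$.
\item Let $U_s$ be as in Theorem \ref{thm2}. Then $\|u_0^j-U_s\|_{s,\tau,l}\to0$ for all $s>2$ and all $\tau,l$, and $T_{k_j}(u_0^j)\to0$.
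\item Let $U_s$ be as in Theorem \ref{thm2} and let $\tau>0$ be small. Then $\|u_0^j-U_s\|_{2,\tau,l}\to0$ for all $l$, and $T_{k_j}(u_0^j)\le C\tau$.
\end{enumerate}
\end{corollary}

When $U_s$ decays fast enough and is compatible at the wall, these data have a unique local Gevrey solution \cite{DG}. By uniqueness it has the period of the data, so its lifespan is positive and obeys the above bounds. Part (3) shows that the Gevrey 2 radius limits the existence time, however small the perturbation is.

The short period can be traded for a large shear, because $ku(t,x/k,y)$ is again a solution. Thus \eqref{life} bounds the existence time of \emph{every} $2\pi$-periodic Lipschitz solution with datum $kU_s+k\ep\cos(x)\Phi_k$, and $k\ep$ may be smaller than any power of $1/k$.

Breakdown for the Prandtl equations was proved earlier by E and Engquist \cite{EE}, by Kukavica, Vicol and Wang \cite{KVW}, and by Collot, Ghoul, Ibrahim and Masmoudi \cite{CGIM}. These works treat solutions that are odd in $x$, and use a compression on the symmetry axis which is also present without viscosity. Numerical evidence of arbitrarily short blow-up times in $H^1$ is given in \cite{GSS}. In our situation $\pd_xu_0$ is arbitrarily small, so the inviscid characteristics, cf.\ \cite{HH}, do not cross for a very long time. The breakdown is caused by viscosity.

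Several ingredients of the proof have known antecedents. The functional is of Arnold's energy--Casimir type, as used for convex hydrostatic flows in \cite{Br}. The use of a convexity energy near the critical point and a monotonicity energy away from it comes from \cite{GM}. We also use Sturm's zero number argument, cf.\ \cite{An}, and a hypocoercive cross term as in \cite{DMS}.

Section 2 contains the proofs. Section 3 treats three space dimensions and lists what remains open.

\section{Nonlinear instability}

Throughout, $u$ is a Lipschitz solution of period $2\pi/k$ with data as in Theorem \ref{thm1} or \ref{thm2}, and $k$ is large. In both cases \eqref{data} holds. We write $\om=\pd_yu$ and $\kappa=\pd_y^2u$. Constants $c,C$ are independent of $k$, $\ep$ and the solution, and $f\simeq g$ means $cg\le f\le Cg$.

\subsection{Instability mechanism}

We start with a chain rule.

\begin{lemma}\label{chain}
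For a $C^2$ function $G(t,x,\xi,p)$, the composite $G=G(t,x,u,\om)$ satisfies
\begin{equation}\label{cons}
\begin{split}
&\pd_tG+\pd_x(uG)+\pd_y(vG-\pd_yG)=\cl G,\\
&\cl G:=G_t+uG_x-G_{\xi\xi}\om^2-2G_{\xi p}\om\kappa-G_{pp}\kappa^2 .
\end{split}
\end{equation}
Moreover $|\om|\le\|\pd_yu_0\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Both $f=u$ and $f=\om$ solve $\pd_tf+\pd_x(uf)+\pd_y(vf)=\pd_y^2f$, with $f,\pd_yf\in L^\infty_{loc}$. Mollify this equation. The commutator with $\pd_x(u\,\cdot)$ tends to zero in $L^1_{loc}$ by Friedrichs' lemma. So does the commutator with $\pd_y(v\,\cdot)$, since $v$, $\pd_yv$, $f$ and $\pd_yf$ are locally bounded. The ordinary chain rule then gives \eqref{cons} in the limit.

Extend the unknown $u$ oddly across $y=0$, and the transport field by $(u(|y|),\operatorname{sgn}(y)v(|y|))$. Both equations persist, so the wall produces no boundary term when $G$ is independent of $x$ and even in $\xi$. Take the convex function $G=(|p|-\|\pd_yu_0\|_{L^\infty})_+^3$. The composite has bounded support in $y$, and integration gives the bound on $\om$.
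\end{proof}

The operator $\cl$ obeys the rules of a heat operator. For example,
\[
\cl(FG)=F\cl G+G\cl F-2\pd_yF\,\pd_yG .
\]
We use \eqref{cons} only after integration in $y$, which removes $v$.

Let $V(t,y)$ be a solution of the heat equation with $V_{yy}<0$. Define $Y(t,p)$ by $V_y(t,Y)=p$, and set
\[
H=V(t,Y),\qquad A=H-pY,\qquad J=-1/V_{yy}(t,Y)>0 .
\]
Thus $A(t,p)$ is the Legendre transform of $V$. Differentiation gives
\begin{equation}\label{leg}
\begin{gathered}
A_p=-Y,\qquad A_{pp}=J,\qquad A_t=-1/J,\\
H_p=-pJ,\qquad H_t=H_{pp}/J^2,\qquad J_t=-(1/J)_{pp}.
\end{gathered}
\end{equation}
Evaluate these functions at $p=\om$ and put
\begin{equation}\label{ew}
w=u-H(t,\om),\qquad e=1+J\kappa=\pd_y\big(y-Y(t,\om)\big).
\end{equation}
Then $\pd_yw=\om e$, and both $w$ and $e$ vanish when $u=V$. From \eqref{leg} we obtain the exact nonlinear identities
\begin{equation}\label{key}
\cl\big(A(t,\om)-u\big)=-\frac{e^2}{J}+2\pd_y\om,\qquad
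\cl w=\frac{H_{pp}}{J^2}\,e(e-2).
\end{equation}

So a suitably normalized integral $Q$ of $A(t,\om)-u$ decreases in time. It has no sign, because the flow on one side of the critical point can be displaced vertically relative to the other side. This is the instability of \cite{GD}. As an illustration, take $V=-t-y^2/2$. The second identity in \eqref{key} linearizes to
\[
w_t+Vw_x=w_{yy}-2w_y/y,
\]
which has the growing solution $\exp\big(ik(x+t^2/2)+2\alpha t-\alpha y^2\big)$, where $8\alpha^2=-ik$ and $\Re\alpha>0$. Compare the explicit modes in \cite{DK1}.

Our data have $Q(0)<0$. We will show that on most time intervals of length $k^{-1/2}$ the dissipation controls $-Q$, \emph{even when the perturbation is not small}. Then $-Q$ keeps growing exponentially, which contradicts a polynomial a priori bound. Smallness is replaced by the geometric information of the next subsection.

\subsection{Level sets of the tangential velocity}

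\begin{lemma}\label{sturm}
Fix $s<t$ and $x,\xi\in\R$. On $[s,t]\times[0,\infty)$ let
\[
z(\tau,y)=u(\tau,x+\xi(\tau-t),y)-\xi .
\]
Every component of $\{z\ne0\}$ which is bounded and stays away from $y=0$ meets $\tau=s$. If $\xi\notin\{0,U_0\}$, then every component meets $\tau=s$, and $z(t,\cdot)$ has at most as many sign changes as $z(s,\cdot)$.
\end{lemma}

\begin{proof}
For almost every $x$ we have $z_\tau-z_{yy}=-z\,\pd_xu-vz_y$. So on bounded sets $|z_\tau-z_{yy}|\le C_u(|z|+|z_y|)$, with $C_u$ depending on $u$. This extends to every $x$ because $u$ and $\om$ are continuous. For a component $O$ as in the first statement, multiplication by $z1_O$ gives
\[
\frac{d}{d\tau}\int z^21_O\,dy\le C_u'\int z^21_O\,dy .
\]
Hence $O$ meets $\tau=s$.

If $\xi\notin\{0,U_0\}$, any other component contains the line $y=0$ or a neighbourhood of $y=\infty$, so it also meets $\tau=s$. Points on $\tau=t$ with alternating signs are therefore joined to $\tau=s$ by paths of constant sign. Paths of opposite signs are disjoint, so the endpoints keep their order.
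\end{proof}

Shrinking $I$, we assume $U_s''<0$ on $I$. Then $u_0(x,\cdot)$ is uniformly concave on $I$. Let $m_0=U_s(a)$. By Sard's theorem there is a regular value $\xi_0<m_0$ of $U_s$, different from $0$ and $U_0$, such that the component of $\{U_s>\xi_0\}$ containing $a$ has its closure in the interior of $I$. Choose $d_0>0$ so that $\mathcal B=[\xi_0-3d_0,\xi_0+3d_0]$ consists of regular values different from $0$ and $U_0$. If $\eta$ is small, there is an $n$ such that every $u_0(x,\cdot)$ takes every value in $\mathcal B$ exactly $n$ times, transversally.

\begin{lemma}\label{level}
There is $T_0>0$, depending only on $U_s$ and these choices, such that the following holds for $t\le T_0$ as long as the solution exists. The set $\{y:u(t,x,y)\ne\xi_0\}$ consists of $n+1$ intervals, and for each $j$ the $j$-th intervals form a relatively open set in $(t,x,y)$. Let $Z$ be the one containing the points $(0,x,a)$, and let $m(t,x)$ be the maximum of $u$ on its section $Z(t,x)$. Then $m$ is continuous and:
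\begin{enumerate}
\item[(i)] If $s<t$ and $\xi_0<\xi<m(t,x)$, then $m(s,x-\xi(t-s))>\xi$.
\item[(ii)] On $Z(t,x)$, the function $u$ is first nondecreasing and then nonincreasing.
\item[(iii)] Let $\xi_0<\xi'<\xi''$ and $m(t_0,\cdot)\ge\xi''$. If $|\om|\le\Omega$ on $Z\cap\{\xi'<u<\xi''\}$ for $t_0\le t\le t_1$, then
\[
m(t_1,\cdot)\ge\xi''-C\Omega\sqrt{t_1-t_0},
\]
provided the right side exceeds $\xi'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $(P_d)$ holds at time $t$ if for every $x$ there are $0=y_0<\dots<y_n$ at which $u-\xi_0$ has alternating signs and modulus greater than $d$. This condition is open in $t$. Let $t_*\le T_0$ be the supremum of the times up to which $(P_{d_0})$ holds. By uniform continuity, $(P_{d_0/2})$ holds on $[0,t_*]$. We first work on this interval.

By Lemma \ref{sturm}, $u-\xi$ has at most $n$ sign changes for $\xi\in\mathcal B$. So each level within $d_0/2$ of $\xi_0$ is crossed exactly once in each $(y_{j-1},y_j)$, and nowhere else. Hence $\{u\neq\xi_0\}$ consists of $n+1$ intervals, containing $y_0,\dots,y_n$ respectively. The same $y_j$ serve for nearby $(t,x)$. This gives the openness and the continuity of $m$. Apart from the first and the last, the $n+1$ open sets are bounded in $y$ and stay away from the wall. So (i) follows from Lemma \ref{sturm}.

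If (ii) fails, there are $y'<y''<y'''$ in $Z(t,x)$ and $\xi\notin\{0,U_0\}$ with $u(y'')<\xi<\min(u(y'),u(y'''))$. By Lemma \ref{sturm}, the points $(t,y')$ and $(t,y''')$ are joined to $\tau=0$ within $\{z>0\}$. These paths stay in $Z$. Since $u_0$ is concave on $I$, their endpoints can be joined along $\tau=0$ within $\{z>0\}$. Then no path in $\{z<0\}$ joins $(t,y'')$ to $\tau=0$, contrary to Lemma \ref{sturm}.

We prove (iii) using only (i) and the fact that the levels in $(\xi',\xi'')$ are crossed at most $n$ times in $Z(t,x)$. Let $m_*(t)$ be the minimum of $m$ over $[t_0,t]\times\R$, truncated to $[\xi',\xi'']$. Suppose that $t+2\tau\le t_1$, and put
\[
\xi_1=m_*(t+\tau),\qquad \Delta=m_*(t)-\xi_1,\qquad t_2=t+2\tau .
\]
Assume $\Delta>0$. Then $m(t,\cdot)\ge\xi_1+\Delta$, while $m(t',x')\le\xi_1$ at some point with $t\le t'\le t+\tau$. With $x_2=x'+\xi_1(t_2-t')$, (i) gives
\[
m(t_2,x)\le\xi_1+\Delta/3\qquad\text{for }0<x-x_2<\tau\Delta/3 .
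\]
Take nonnegative bump functions $\phi_1$ and $\phi_2$, supported in $(\frac13,1)$ and $(0,\frac13)$, and let
\[
G(s,x,\xi)=\phi_1\Big(\frac{\xi-\xi_1}{\Delta}\Big)\,\phi_2\Big(\frac{x-x_2-\xi(s-t_2)}{\tau\Delta}\Big).
\]
For $t\le s\le t_2$ we have $G_s+\xi G_x=0$ and $|G_{\xi\xi}|\le C\Delta^{-2}$, and the support in $x$ has length at most $C\tau\Delta$. By the area formula, $\int\om^2dy\le n\Omega\Delta$ on the support. So \eqref{cons} shows that $\iint_ZG(s,x,u)\,dx\,dy$ varies by at most $Cn\Omega\tau^2$ over $[t,t_2]$. It vanishes at $s=t_2$. At $s=t$ it is at least
\[
\Omega^{-1}\iint G\,dx\,d\xi=c\,\tau\Delta^2/\Omega .
\]
Hence $\Delta\le C\Omega\sqrt{n\tau}$. Sum this over the intervals between the times $t_1-2^{-j}(t_1-t_0)$ and use the continuity of $m_*$. This proves (iii).

The same argument applies to each of the $n-1$ bounded sets, after the symmetry $(x,u)\mapsto(-x,-u)$ where $u<\xi_0$. Use it for levels in $\mathcal B$, with the bound on $\om$ from Lemma \ref{chain}. If $T_0$ is small, $|u-\xi_0|$ exceeds $2d_0$ somewhere on every section of these sets, up to time $t_*$. The same is true on the first and last intervals, since $0,U_0\notin\mathcal B$. Thus $(P_{2d_0})$ holds at $t_*$. So $t_*$ equals $T_0$ or the final time of the solution.
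\end{proof}

\subsection{Estimates in the critical layer}

Let $r=k^{-1/4}$. The change of variables
\[
t=r^2t',\quad x=m_0t+r^4x',\quad y=a+ry',\quad u=m_0+r^2u',\quad v=v'/r
\]
preserves the equations, the identity \eqref{cons}, and statements (i)--(iii). We drop the primes. The period is now $2\pi$, and $\av{\cdot}$ denotes the average in $x$. The level $\xi_0$ becomes $-R_0$, with $R_0=(m_0-\xi_0)\sqrt k$. The amplitude becomes
\[
\sigma=\ep\sqrt k\le k^{-3/2}.
\]

Let $V$ be the restriction of $u_s$ to $I$, in the new variables. After decreasing $T_0$,
\[
-V_{yy}\simeq1,\qquad|\pd_y^3V|\le Cr,\qquad|\pd_y^4V|\le Cr^2 .
\]
The functions in \eqref{leg} are defined for $|p|\le p_0/r$, for some $p_0>0$. They satisfy $J\simeq1$, $|J_p|\le Cr$ and $|J_{pp}|\le Cr^2$. Put
\[
\bar m(t)=\max_yV=H(t,0),\qquad\mu=m-\bar m,\qquad M(t)=\max_xm(t,x).
\]
Then $\bar m(0)=0$, $-C\le\bar m'\le0$ and $|\mu(0,\cdot)|\le1$.

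Set $R=\delta\sqrt k$, where $\delta\in(0,1)$ is a small constant with $3R<R_0$. We consider only times $t\le c_0R$, with $c_0$ so small that Lemma \ref{level} applies and $\bar m\ge-R/4$.

\begin{lemma}\label{barrier}
If $b\ge1$ and $\mu\le b$ on $[0,t_1]$, then $\om^2\le C(2b+\bar m-u)$ in $Z$ for $t\le t_1$. The constant does not depend on $\delta$.
\end{lemma}

\begin{proof}
Let $\Theta=\om^2/2-C_1(2b+\bar m-u)$. If $C_1$ is large, then $\Theta<0$ at $t=0$, by concavity. Also $\Theta<0$ near the lateral boundary of $Z$, where $\om^2\le C\sqrt k$ and $\bar m-u\ge R_0/2$. On $\{\Theta>0\}$ we have $|\om|\ge1$. Since $\pd_y\Theta=\om(\kappa+C_1)$, on this set
\[
\cl\Theta\le C_1^2-\kappa^2\le2C_1|\kappa+C_1|\le2C_1|\pd_y\Theta| .
\]
Hence $\cl(\Theta_+^3)\le C\Theta_+^3$, and $\Theta_+=0$ by \eqref{cons} and Gronwall's inequality.
\end{proof}

Let $h=4\lceil C_3\log R\rceil$. Until the last step of the proof we assume that
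\begin{equation}\label{boot}
|\mu|\le C_2h\quad\text{on }[0,T_1],\qquad T_1\le c_0R .
\end{equation}
The constant $C_2$ will be fixed first, then $C_3$, and finally $k$ is taken large. In Lemmas \ref{column}--\ref{growth} the constants do not depend on $C_3$. We write $P(b)$ for any quantity bounded by $Cb^C$.

By \eqref{boot}, $m>-R/2$. By Lemma \ref{barrier}, $|\om|\le C\sqrt R$ on $Z\cap\{u\ge-2R\}$. We fix $\delta$ so small that these values of $\om$, and the slopes of $V$ at all levels above $-3R$, lie in $|p|\le p_0/r$.

By (i), $M$ is nonincreasing. If $t-s\ge1$, the points $x-\xi(t-s)$ cover a full period as $\xi$ ranges over an interval of length $2\pi$. Therefore (i) also gives the Harnack-type inequality
\begin{equation}\label{harnack}
\min_xm(s,x)\ge M(t)-2\pi\qquad\text{for }s+1\le t\le T_1 .
\end{equation}

Unless otherwise stated, sets and integrals in $y$ are taken within $Z(t,x)$. A maximum point divides this interval into a rising side and a falling side, and $w=\mu$ at that point. On each side, $\bar y(t,\xi)$ denotes the point of the corresponding side of $V$ at which $V=\xi$, and $\bar\om(t,\xi)=V_y(t,\bar y)$. Thus
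\[
H(t,\bar\om)=\xi,\qquad \bar\om^2\simeq\bar m-\xi .
\]
We often omit the argument $t$. Define
\begin{gather*}
\Sigma(\xi)=\int(V-\xi)_+dy,\qquad \Lambda(\xi)=|\{V>\xi\}|=-\Sigma'(\xi),\\
q=\int_{u>-R}\big(A(\om)-u\big)dy-\Sigma(-R),\qquad \ell=|\{u>-R\}|-\Lambda(-R),\\
D=\int_{u>-R}e^2dy,\qquad\cD=\av D,\qquad\lambda=\av\mu,\qquad X^2=\av{(\mu-\lambda)^2}.
\end{gather*}
The energy $q$ and the excess thickness $\ell$ both vanish when $u=V$.

We also compare $u$ with the profile $V+\mu$, which has the same maximum. Put $\hat\om=\bar\om(u-\mu)$, so that $\hat\om^2\simeq m-u$, and
\[
q_0=\int_{u>-R}\big(A(\om)-u+\mu\big)dy-\Sigma(-R-\mu),\qquad f=|\{u>-R\}|-\Lambda(-R-\mu).
\]
The change of variables $du=\om\,dy$ on each side gives $\int_{u>-R}\om\,\bar y(u-\mu)\,dy=-\Sigma(-R-\mu)$. Hence
\begin{equation}\label{q0}
q_0=\int_{u>-R}\big(A(\om)-A(\hat\om)-A_p(\hat\om)(\om-\hat\om)\big)dy\simeq\int_{u>-R}(\om-\hat\om)^2dy .
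\end{equation}
Since $w-\mu=H(\hat\om)-H(\om)$ and $\om\hat\om\ge0$, we also have
\begin{equation}\label{wom}
|\om-\hat\om|\,(|\om|+|\hat\om|)\le C|w-\mu| .
\end{equation}

\begin{lemma}\label{column}
At every $(t,x)$ we have $q\le q_0-\mu f$. If $|\mu-\lambda|\le b$ with $1\le b\le Ch$, then
\begin{equation}\label{lowq}
q\ge-\lambda\ell-C(\mu-\lambda)^2-Cb^2D .
\end{equation}
\end{lemma}

\begin{proof}
For any number $\lambda'=O(h)$, the definitions give
\begin{equation}\label{alg}
\begin{split}
q+\lambda'\ell={}&q_0+(\lambda'-\mu)f+\big[\Sigma(-R-\lambda')-\Sigma(-R)-\lambda'\Lambda(-R)\big]\\
&-\big[\Sigma(-R-\lambda')-\Sigma(-R-\mu)-(\lambda'-\mu)\Lambda(-R-\mu)\big].
\end{split}
\end{equation}
At these levels $0\le\Sigma''\le C$. So both brackets are nonnegative, and the second is at most $C(\lambda'-\mu)^2$. The choice $\lambda'=0$ proves the first claim. For the second we take $\lambda'=\lambda$. Let $\nu$ be a large constant multiple of $b$, and split $f=f_1+f_2$, where
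\[
f_1=\int_{-R<u<m-\nu}\Big(1-\frac{\om}{\hat\om}\Big)dy,\qquad f_2=|\{u\ge m-\nu\}|-\Lambda(\bar m-\nu).
\]

For $z\ge0$ one has $|1-z|\le2(1-z)^2+\sqrt{2z}\,|1-z|$. Also $\int|\om||\hat\om|^{-3}dy\le C\nu^{-1/2}$ over the domain of $f_1$. By \eqref{q0} and the Cauchy--Schwarz inequality,
\begin{equation}\label{far}
|f_1|\le C\big(\nu^{-1}q_0+\nu^{-1/4}\sqrt{q_0}\big).
\end{equation}
With our choice of $\nu$, this gives $|\lambda-\mu||f_1|\le q_0+C(\lambda-\mu)^2$.

Let $[y_1,y_2]=\{u\ge m-\nu\}$ and $L=y_2-y_1$. Test $e=\pd_y(y-Y(\om))$ against $\min(y-y_1,y_2-y)$. Since $|Y(\om)-Y(0)|\le C|\om|$ and $\int_{y_1}^{y_2}|\om|\,dy=2\nu$, we get
\[
L^2\le C\nu+CL^{3/2}\sqrt D,\qquad\text{hence}\qquad L\le C(\sqrt\nu+D).
\]
If $D\ge1$, it follows that $|f_2|\le C\sqrt\nu\,D$.

If $D\le1$, then $L\le C\sqrt\nu$. Integrating $e$ and $\pd_yw=\om e$ from the maximum point gives $|\om|\le C\sqrt\nu$ and $|w-\mu|\le C\nu^{3/4}\sqrt D$ on $[y_1,y_2]$. By \eqref{wom}, $|\om-\hat\om|\le C\nu^{1/4}\sqrt D$ at both endpoints. Therefore
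\[
|f_2|=\Big|\int_{y_1}^{y_2}e\,dy+\big[Y(\om)-Y(\hat\om)\big]_{y_1}^{y_2}\Big|\le C\nu^{1/4}\sqrt D .
\]
In both cases $|\lambda-\mu||f_2|\le(\lambda-\mu)^2+Cb^2D$. Now \eqref{alg} gives \eqref{lowq}.
\end{proof}

Next we show that the dissipation controls $\mu$. The estimate for $X^2$ is linear in $\cD$ and requires no smallness.

\begin{lemma}\label{poinc}
Suppose $|\mu-\lambda_0|\le b$ on $[t_1,t_2]\subset[0,T_1]$, where $\lambda_0$ is a constant and $1\le b\le Ch$. Let $\vartheta(t)$ satisfy $|\vartheta|+|\vartheta'|\le C$ and $\vartheta(t_2)=0$. Then
\begin{equation}\label{X}
\int_{t_1}^{t_2}\vartheta^2X^2dt\le P(b)\Big(\int_{t_1}^{t_2}\cD\,dt+\big[\vartheta^2(X^2+\cD)\big](t_1)\Big).
\end{equation}
Moreover, for $t\le T_1$,
\begin{equation}\label{lam}
|\lambda(t)-\lambda(0)|\le P(h)\Big(\sqrt{\cD(0)}+\sqrt{\cD(t)}+\int_0^t\big(\sqrt\cD+\cD\big)dt'\Big).
\end{equation}
\end{lemma}

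\begin{proof}
Write $P=P(b)$. Choose a smooth $g$, with $|g'|+|g''|\le C$, such that $g(w)=w-\lambda_0$ for $|w-\lambda_0|\le b$ and $g(w)=0$ for $|w-\lambda_0|\ge2b$. Let $\mathcal S$ be the part of the rising side where $\om\le2$ and $|w-\lambda_0|\le2b$. On $\mathcal S$ we have $u=\bar m+\lambda_0+O(b)>-R$. By monotonicity,
\begin{equation}\label{supp}
\int_{\mathcal S}\om\,dy\le Cb,\qquad|\mathcal S\cap\{\om\ge1\}|\le Cb,\qquad\int_{\mathcal S}\om|e|\,dy\le C\sqrt{bD}.
\end{equation}

Let $\tilde g$ be $g$ or $(w-\lambda_0)g$. Let $\zeta(t,p)$ be bounded, continuous and supported in $1\le p\le2$. We claim that
\begin{equation}\label{mom}
\int\tilde g(w)\frac{\zeta(t,\om)}{J}\,dy=\tilde g(\mu)\int\zeta\,dp+\mathcal R,\qquad|\mathcal R|\le P\min(1,\sqrt D).
\end{equation}
Both main terms are bounded by $P$, by \eqref{supp}. Write $1/J=-\kappa+e/J$, and let $\hat\zeta(p)=\int_p^\infty\zeta$. Integration of $\pd_y\big(\tilde g(w)\hat\zeta(\om)\big)$ over the rising side gives
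\[
-\int\tilde g(w)\zeta\kappa\,dy=\tilde g(\mu)\hat\zeta(0)-\int_{\mathcal S}\tilde g'(w)\hat\zeta(\om)\,\om e\,dy .
\]
With \eqref{supp}, this proves \eqref{mom}.

Fix $\zeta_0\in C_c^\infty(1,2)$ with $\zeta_0\ge0$ and $\int\zeta_0=1$, and let $\zeta_1=\zeta_0'$. Put $\bar c=\bar m+\lambda_0$, $\pd_\tau=\pd_t+\bar c\,\pd_x$, and
\[
F_i=g(w)\frac{\zeta_i(\om)}{J},\quad\rho_i=\int F_i\,dy,\quad j_i=\int(u-\bar c)F_i\,dy,\quad s_i=\int\cl F_i\,dy .
\]
By \eqref{cons}, $\pd_\tau\rho_i+\pd_xj_i=s_i$. Since $u-\bar c=(w-\lambda_0)+(H-\bar m)$, formula \eqref{mom} gives
\begin{align*}
\rho_0&=\mu-\lambda_0+\mathcal R,& j_0&=(\mu-\lambda_0)^2+\beta_0(\mu-\lambda_0)+\mathcal R,\\
\rho_1&=\mathcal R,& j_1&=\beta_1(\mu-\lambda_0)+\mathcal R .
\end{align*}
Here each $\mathcal R$ is bounded as in \eqref{mom}, and $\beta_i(t)=\int(H-\bar m)\zeta_i\,dp$ is bounded. Moreover $\beta_1=\int pJ\zeta_0\,dp\ge c$.

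Using \eqref{key}, $\pd_yw=\om e$ and $\kappa=(e-1)/J$, we find
\[
\cl F_i=g(w)\frac{\tilde\zeta_i(t,\om)}J+O\big(P(|e|+e^2)\big)1_{\mathcal S\cap\{\om\ge1\}},
\]
where
\[
\tilde\zeta_i=J\,\pd_t\Big(\frac{\zeta_i}J\Big)-\frac1J\,\pd_p^2\Big(\frac{\zeta_i}J\Big).
\]
Because $J_t=-(1/J)_{pp}$, we have $\int\tilde\zeta_i\,dp=\pd_t\int\zeta_i\,dp=0$. Hence $|s_i|\le P(\sqrt D+D)$. Taking $\lambda_0=0$, $b=C_2h$ and integrating $\av{\rho_0}'=\av{s_0}$ gives \eqref{lam}.

Let $\pd_x^{-1}$ denote the primitive with zero mean, and let $\Pi=\pd_x^{-1}(\rho_0-\av{\rho_0})$. This function is Lipschitz, and
\[
\pd_\tau\Pi=-(j_0-\av{j_0})+\pd_x^{-1}(s_0-\av{s_0}).
\]
The preceding bounds give, with norms in $x$,
\begin{gather*}
\|\pd_x\Pi-(\mu-\lambda)\|_{L^2}+\|\rho_1\|_{L^2}\le P\min(1,\sqrt\cD),\\
\|\Pi\|_{L^\infty}\le P\min(1,X+\sqrt\cD),\\
\|j_0-\av{j_0}\|_{L^2}\le P(X+\sqrt\cD),\qquad\|s_i\|_{L^1}\le P(\sqrt\cD+\cD).
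\end{gather*}
Therefore $|\av{\rho_1\Pi}|\le P(X\sqrt\cD+\cD)$, and
\[
\frac d{dt}\av{\rho_1\Pi}=\av{j_1\pd_x\Pi}+\av{s_1\Pi}+\av{\rho_1\pd_\tau\Pi}\ge\beta_1X^2-P(X\sqrt\cD+\cD).
\]
Multiply by $\vartheta^2$, integrate by parts in time, and use Young's inequality. This gives \eqref{X}.
\end{proof}

\subsection{Construction of the Lyapunov functional}

We first examine the data. Let $V_0=V(0,\cdot)$. By \eqref{data} and Taylor's formula, on $Z(0,x)$
\[
u_0=V_0\big(y-\sigma\varphi(y)\cos x\big)+K\sigma\cos x+O(\sigma R^{-2})\quad\text{in }W^{2,\infty}_y .
\]
Hence, at $t=0$,
\begin{gather*}
\mu=K\sigma\cos x+O(\sigma R^{-2}),\qquad f=\sigma\cos x+O(\sigma R^{-2}),\\
|e|\le C\sigma\big(1_{[1,2]}(y)+R^{-2}\big).
\end{gather*}
The maximum is attained at a point $y_*=O(\sigma)$, and $|\om|\simeq|y-y_*|$. So $|w-\mu|\le C\sigma(1_{y\ge1}+R^{-2}\om^2)$. By \eqref{q0} and \eqref{wom}, $q_0\le C\sigma^2$, with $C$ independent of $K$. Lemma \ref{column} then gives $\av q\le(C-K/2+o(1))\sigma^2$. We fix $K$ so that
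\begin{equation}\label{init}
\av q(0)\le-3\sigma^2,\qquad\text{and note that}\qquad(\lambda^2+X^2+\cD)(0)\le C\sigma^2 .
\end{equation}

The size of the perturbation will be measured by
\[
S(t)=\sigma^2+\int_0^t\cD\,dt' .
\]
The functional is $Q=\av q+E$, where $E$ accounts for the region $u\le-R$.

\begin{lemma}\label{lyap}
There are $\gamma\in(0,\frac14]$, independent of $k$, and a bounded function $E(t)\ge0$ such that on $[0,T_1]$
\begin{gather}
\av q+E+cS\le CR^{-\gamma}\int_0^tE,\label{La}\\
|\av\ell|\le CR^{-1/4}\Big(\sigma+\sqrt E+\int_0^t\sqrt E\Big)+CR^{-1}E,\label{Lb}\\
S\le R^3 .\label{Lc}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: localization.} Let $\chi_0$ be a smooth nondecreasing function of $u/R$, equal to $0$ for $u\le-2R$ and to $1$ for $u\ge-R$. Put $\chi=\chi_0^N$, where $N=\lceil12\log(1/\sigma)\rceil$ for Theorem \ref{thm1} and $N=2$ for Theorem \ref{thm2}. Since $\theta<\frac14$, in both cases $N^2/R\le R^{-\gamma}$ for some $\gamma\in(0,\frac14]$.

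Let $\chi_1(u)$ be smooth, equal to $1$ for $u\le-R$ and to $0$ for $u\ge-R/2$. Put
\[
G=A(t,\om)-u+\om\beta(t,u),\qquad\beta=\chi_1(u)\,\bar y(t,u).
\]
Because $m>-R/2$, the two branches of $\bar y$ are used on separated sets. So \eqref{cons} applies to $\chi G$. From now on $\bar\om=\bar\om(t,u)$. On $\{u\le-R\}$ the function $G$ equals
\[
F=A(\om)-A(\bar\om)-A_p(\bar\om)(\om-\bar\om)\simeq(\om-\bar\om)^2 .
\]

An integral of the form $\int g(t,u)\om\,dy$, taken over one side and over levels below $-R/2$, is an integral in $du$. It therefore has the same value for $u$ and for $V$. Consequently, with $E_1=\langle\int_{u\le-R}\chi F\,dy\rangle$,
\[
Q_1:=\av q+E_1=\av{\int\chi G\,dy}-\Big(\int\chi G\,dy\Big)\Big|_{u=V}.
\]
By \eqref{key},
\[
\cl G=-e^2/J+\beta_t\om+\pd_y(2\om-\beta_u\om^2).
\]
On the support of $\chi'$ we have $\beta_u=1/\bar\om$, so $\beta_u\om^2-2\om=(\om-\bar\om)^2/\bar\om-\bar\om$. Integrate $\cl(\chi G)$ in $y$, and subtract the same identity for $V$. The term $\int(\chi\beta_t-\chi'\bar\om)\om\,dy$ cancels, and we obtain
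\[
Q_1'=\av{\int\Big(-\chi\frac{e^2}J+\chi'\om\frac{(\om-\bar\om)^2}{\bar\om}-\chi''\om^2F-2\chi'\om\,\pd_yF\Big)dy}.
\]

In the zone $-2R<u<-R$ we have $|\bar\om|\simeq\sqrt R$ and $|\om|\le C\sqrt R$. There
\[
\pd_yF=\big(A_p(\om)-A_p(\bar\om)\big)\frac{e-1}J+(\om-\bar\om)+\frac{(\om-\bar\om)^2}{\bar\om}.
\]
Since $|J_p|\le CR^{-1/2}$, this gives $|\pd_yF|\le C\sqrt F|e|+CR^{-1/2}F$. Moreover
\[
R^{-1}\chi'+|\chi''|+\chi'^2/\chi\le CN^2R^{-2}\chi_0^{N-2}.
\]
By Young's inequality,
\begin{equation}\label{Q1}
Q_1'\le-c\cD+CR^{-\gamma}\cW,\qquad\cW:=R^{-1/2}\av{\int_{-2R<u<-R}\chi_0^{N-2}|\om|F\,dy}.
\end{equation}
Since $\int|\om|\,dy=2R$ over this zone, $\cW\le CR^{3/2}$.

At $t=0$ and for $-2R<u\le-R$, we have $|H(\bar\om)-H(\om)|=|w|\le C\sigma$. So $|\om-\bar\om|\le C\sigma R^{-1/2}$ there, and $E_1(0)\le C\sigma^2R^{-1/2}$.

\emph{Step 2: mass.} Let $\cM=\av{\int\chi(u)dy}-\int\chi(V)dy$. By \eqref{cons} and the Cauchy--Schwarz inequality,
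\begin{equation}\label{M}
|\cM'|=\Big|\av{\int\chi''\om(\om-\bar\om)\,dy}\Big|\le CN^2R^{-5/4}\sqrt\cW\le CR^{-1/4}\sqrt\cW .
\end{equation}
For $-2R\le\xi\le-R$ we have $|\{u_0>\xi\}|=\Lambda(\xi)+\sigma\cos x+O(\sigma R^{-1/2})$. Hence $|\cM(0)|\le C\sigma R^{-1/2}$. The argument for \eqref{far}, with $\nu\simeq R$, gives
\begin{equation}\label{Ml}
|\cM-\av\ell|=\Big|\av{\int_{u\le-R}\chi\Big(1-\frac\om{\bar\om}\Big)dy}\Big|\le C\big(R^{-1}E_1+R^{-1/4}\sqrt{E_1}\big).
\end{equation}

By \eqref{M} and $T_1\le c_0R$, we have $\av{|\{u>-R\}|}\le CR^{3/2}$. As $|A(\om)-u|\le CR$ on this set, $Q_1\ge-CR^{5/2}$. Integrating \eqref{Q1} now gives $S\le CR^{5/2}$, which proves \eqref{Lc}.

\emph{Step 3: the case of Theorem \ref{thm1}.} Take $E=E_1$. Since $\chi_0^{N-2}\le4\chi+2^{2-N}$ and $2^{-N}R^{3/2}\le\sigma^4$, we have $\cW\le C(E+\sigma^4)$. Also $\sigma T_1\to0$. So \eqref{init} and \eqref{Q1} give \eqref{La}, while \eqref{M} and \eqref{Ml} give \eqref{Lb}.

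\emph{Step 4: the case of Theorem \ref{thm2}.} Here we add the rest of the half-line. We use the original variables until \eqref{E2}.

By Lemma \ref{sturm}, the superlevel sets of $u(t,x,\cdot)$ in $[0,\infty)$ are intervals. So $u$ rises from $0$ to its maximum and then falls to $U_0$.

By \eqref{B}, $U_s-U_0$ decays exponentially and has a Lipschitz logarithm for large $y$. The heat kernel therefore gives $|\pd_y^ju_s|\le C(U_s-U_0)$ there, for $1\le j\le3$. After decreasing $T_0$, it follows that $-\pd_yu_s\simeq u_s-U_0\simeq U_s-U_0$ for large $y$. Thus $\bar\om(t,\xi)$ is defined on both sides of $u_s$ for $\xi\le m_0-\delta$. On the rising side it extends to a smooth even function of $\xi$. On the falling side
\[
|\bar\om|\le C(\xi-U_0),\qquad|\bar\om_\xi|\le C,\qquad|\bar\om_{\xi\xi}|\le C/(\xi-U_0).
\]

On the falling side we also have $|\om|\le C(u-U_0)$. To see this, apply \eqref{cons} to the convex function $(-\om-C(u-U_0)-\nu)_+^3$ with $\nu>0$. If $C$ is large, it vanishes at $t=0$, for $u\ge\xi_0$, and for large $y$. So it vanishes identically, and we let $\nu\to0$.

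Let $d=\om-\bar\om$, with $d=0$ where $u=U_0$ on the falling side. Crocco's equation $\bar\om_t=\bar\om^2\bar\om_{\xi\xi}$ gives
\[
\cl d=\bar\om_{\xi\xi}(\om+\bar\om)d=O(|d|).
\]
Hence, for a smooth cut-off $0\le\phi(u)\le1$,
\[
\cl(\phi^2d^2)\le C\phi^2d^2+C\big(|\phi''|+\phi'^2\big)\om^2d^2 .
\]
Take $\phi=1-\chi_0$. On the falling side, multiply it by a further cut-off that vanishes for $u-U_0\le\nu$ and equals $1$ for $u-U_0\ge2\nu$. The integral of the additional error is $O(\nu^2)$, and we let $\nu\to0$. The wall contributes nothing, by the reflection in Lemma \ref{chain}.

On the support of $\phi$, the datum equals $U_s+O(\ep)$ on the rising side. On the falling side it equals $U_s(y-\ep k^{1/4}\cos kx)+O(\ep)(U_s-U_0)$. Both expansions can be differentiated once in $y$. So $\int\phi^2d^2dy\le C\ep^2$ at $t=0$.

In the rescaled variables, $E_2=\av{\int(1-\chi_0)^2d^2dy}$, with the integral taken over the whole half-line, therefore satisfies
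\begin{equation}\label{E2}
E_2(t)\le Cr\sigma^2+CR^{-1}\int_0^t(E_2+\cW).
\end{equation}
It is bounded, by Gronwall's inequality applied before letting $\nu\to0$. Take $E=E_1+E_2$. Since $\chi_0^2+(1-\chi_0)^2\ge\frac12$, we have $\cW\le CE$. Adding \eqref{E2} to the integral of \eqref{Q1} gives \eqref{La}, and \eqref{Lb} follows as before.
\end{proof}

\subsection{Proof of the main theorems}

\begin{lemma}\label{growth}
Assume \eqref{boot}, and let $T_1$ be a multiple of $h$. There is $c_1>0$, independent of $C_3$, such that
\begin{equation}\label{grow}
S(t_0+h)\ge e^{c_1h}S(t_0)
\end{equation}
for every multiple $t_0<T_1$ of $h$. Moreover, on $[0,T_1]$,
\begin{equation}\label{lam2}
\lambda^2\le P(h)(S+\cD).
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $t_0$. Suppose that \eqref{grow} holds for the smaller multiples of $h$. Since $S$ is nondecreasing and $e^{c_1h}\ge2$, summation of a geometric series gives
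\begin{equation}\label{hist}
\int_0^tS\le ChS(t),\qquad\int_0^t\sqrt S\le Ch\sqrt{S(t)}\qquad\text{for }t\le t_0+h .
\end{equation}
The Cauchy--Schwarz inequality on unit intervals then gives $\int_0^t\sqrt\cD\le Ch\sqrt{S(t)}$. If $S(t)\le1$, \eqref{lam2} follows from \eqref{lam} and \eqref{init}. If $S(t)\ge1$, it follows from \eqref{boot}. So \eqref{lam2} holds for $t\le t_0+h$.

Let $b(t)=1+\operatorname{osc}_x\mu$. By \eqref{La} and \eqref{lowq},
\[
E+cS\le|\lambda\av\ell|+C(X^2+b^2\cD)+CR^{-\gamma}\int_0^tE .
\]
By \eqref{Lb} and $|\lambda|\le C_2h$,
\[
|\lambda\av\ell|\le CR^{-1/4}\Big(\lambda^2+\sigma^2+E+\Big(\int_0^t\sqrt E\Big)^2\Big).
\]
Now $R^{-\gamma}P(h)\to0$ as $k\to\infty$. Using \eqref{lam2} and absorbing the small terms, we get
\begin{equation}\label{main}
E+S\le C(X^2+b^2\cD)+\mathcal E,\qquad\mathcal E:=CR^{-\gamma}\Big(\int_0^tE+\Big(\int_0^t\sqrt E\Big)^2\Big).
\end{equation}

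We first show that $\mathcal E$ is negligible. Let $\Gamma$ be the supremum of $S(t+1)^{-1}\int_0^tE$ over $t\le t_0+h-1$. For such $t$, \eqref{hist} and the Cauchy--Schwarz inequality on unit intervals give
\[
\mathcal E(t)\le CR^{-\gamma}h^2\,\Gamma\,S(t+1).
\]
By \eqref{X} on $[0,t+1]$ with $b=C_2h$, and by \eqref{init}, we have $\int_0^tX^2\le P(h)S(t+1)$. Integrating \eqref{main} therefore gives $\Gamma\le P(h)+CR^{-\gamma}h^3\Gamma$. Hence $\Gamma\le P(h)$, and
\begin{equation}\label{err}
\mathcal E(t)\le R^{-\gamma/2}S(t+1)\qquad\text{for }t\le t_0+h-1 .
\end{equation}

Divide $[t_0,t_0+h]$ into $h/4$ intervals of length $4$. The function $M$ is nonincreasing, and by \eqref{boot} it decreases by at most $Ch$ in total. So it decreases by at most a constant on at least half of these intervals. Let $[t,t+4]$ be one of them. By \eqref{harnack},
\[
M(t+4)-2\pi\le m\le M(t)\qquad\text{on }[t,t+3].
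\]
Thus $b\le C$ on $[t,t+3]$, and Lemma \ref{poinc} applies there with a bound independent of $h$. It gives
\[
\int_{t+1}^{t+2}X^2\le C\int_t^{t+3}\cD .
\]
Integrate \eqref{main} over $[t+1,t+2]$ and use \eqref{err}:
\[
S(t)\le C\big(S(t+4)-S(t)\big)+R^{-\gamma/2}S(t+4).
\]
Hence $S(t+4)\ge(1+c)S(t)$. There are at least $h/8$ such intervals, and $S$ does not decrease on the others. This proves \eqref{grow}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
We first fix $C_2$. Suppose that $|\mu|\le h$ on $[0,t_1]$, and that the solution exists up to time $t_1+3h\le c_0R$. Since $M$ is nonincreasing, $\mu\le Ch$ on $[0,t_1+3h]$. Put
\[
\xi'=\bar m(t_1)-C_2h,\qquad\xi''=\bar m(t_1)-h .
\]
By Lemma \ref{barrier}, $\om^2\le CC_2h$ between these levels for $t_1\le t\le t_1+3h$. If $C_2$ is a large constant, Lemma \ref{level}(iii) gives $m\ge\xi''-C\sqrt{C_2}\,h>\xi'$ during this time. Thus
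\begin{equation}\label{ext}
|\mu|\le h\ \text{ on }[0,t_1]\quad\Longrightarrow\quad|\mu|\le C_2h\ \text{ on }[0,t_1+3h].
\end{equation}
This fixes $C_2$, and hence $c_1$. Choose $C_3$ so that $e^{c_1h}\ge R^5$.

Let $T_*=C_4\log(1/\sigma)$, with $C_4$ large. Note that $R^3\le1/\sigma$, so $h\le T_*/3$. For large $k$ we have $2T_*\le c_0R$; in Theorem \ref{thm2} this determines the constant $c$. Suppose that the rescaled solution exists on $[0,2T_*]$.

If $|\mu|\le h$ on $[0,T_*]$, let $T_1$ be the largest multiple of $h$ not exceeding $T_*$. Lemma \ref{growth} gives
\[
S(T_1)\ge\sigma^2e^{c_1(T_*-h)}>R^3,
\]
contrary to \eqref{Lc}.

Otherwise, let $t_1\le T_*$ be the first time at which $\max_x|\mu|=h$. Let $T_1$ be the largest multiple of $h$ not exceeding $t_1+3h$. Then \eqref{boot} holds, by \eqref{ext}. There are two cases.
\begin{itemize}
\item If $\mu(t_1,x)=h$ for some $x$, then $t_1\ge2$, because $\mu\le1+Ct$. By \eqref{harnack}, $\mu\ge h-C$ everywhere during $[t_1-2,t_1-1]$.
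\item If $\mu(t_1,x)=-h$ for some $x$, then by \eqref{harnack}, $\mu\le-h+C$ everywhere during $[t_1+1,t_1+2]$.
\end{itemize}
In both cases $|\lambda|\ge1$ on a unit interval. Integrating \eqref{lam2} over it gives $S(t_1+2)\ge1/P(h)\ge1/R$. Since $T_1-h\ge t_1+2$, \eqref{grow} gives $S(T_1)\ge R^4$. This again contradicts \eqref{Lc}.

So the existence time in the original variables is at most
\[
2r^2T_*\le2C_4k^{-1/2}\log(1/\ep).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), suppose first that the critical point is non-degenerate. Take $1/s<\theta<1/4$, $\ep=\exp(-k^\theta)$ and $u_0=U_s+\ep\cos(kx)\psi\Phi_k$, and apply Theorem \ref{thm1}. If the critical point is degenerate, apply this to $U_s-j^{-1}(y-a)^2\psi$ and take a diagonal sequence. For (2) and (3), apply Theorem \ref{thm2} with $\ep=\exp(-\sqrt k/\log k)$ and $\ep=\exp(-2\tau\sqrt k)$ respectively.
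\end{proof}

\section{Further discussions}

In three space dimensions, the tangential velocity $\mathbf u=(u_1,u_2)$ depends on $(t,x_1,x_2,y)$ and satisfies
\begin{equation}\label{3d}
\begin{cases}
\pd_t\mathbf u+(\mathbf u\cdot\nabla_x)\mathbf u+v\pd_y\mathbf u-\pd_y^2\mathbf u=0,\qquad\nabla_x\cdot\mathbf u+\pd_yv=0,\\
(\mathbf u,v)|_{y=0}=0,\qquad\lim\limits_{y\to+\infty}\mathbf u=\mathbf U_0 .
\end{cases}
\end{equation}
This system is locally well-posed in the Gevrey class 2 \cite{LMY}. Liu, Wang and Yang \cite{LWY} proved linear ill-posedness around shear flows $(U_1,U_2)(y)$ such that
\begin{equation}\label{turn}
U_2'(y_0)U_1''(y_0)\ne U_1'(y_0)U_2''(y_0)\qquad\text{for some }y_0>0 ;
\end{equation}
see \cite{LY} for general decay. The same condition leads to breakdown, even when both components are strictly increasing.

\begin{prop}
Let $U_1$ and $U_2$ satisfy \eqref{A}, with their respective limits, and \eqref{turn}. There are $\mathbf n\in\mathbb Z^2\setminus\{0\}$ and data $\mathbf u_0^k$ converging to $(U_1,U_2)$ uniformly with all derivatives, with the following properties. Each $\mathbf u_0^k$ depends on $x$ as a trigonometric polynomial in $k\,\mathbf n\cdot x$. Any Lipschitz solution of \eqref{3d} with datum $\mathbf u_0^k$, and with the same invariance under translations in $x$, exists for a time at most $t_k$, where $t_k\to0$.
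\end{prop}

\begin{proof}
For $\mathbf n=(U_2'(y_0),-U_1'(y_0))$, the function $n_1U_1+n_2U_2$ has a non-degenerate critical point at $y_0$, by \eqref{turn}. Such a point persists for nearby directions, so we may take $\mathbf n\in\mathbb Z^2$. Changing the sign of $\mathbf n$ if necessary, it is a maximum.

If $\mathbf u$ depends on $x$ only through $\mathbf n\cdot x$, then $\mathbf n\cdot\mathbf u$ solves \eqref{pr} in that variable. Let $\Phi_k$ be associated with $U_s=n_1U_1+n_2U_2$, and take
\[
\mathbf u_0^k=(U_1,U_2)+\exp(-k^{1/5})\cos(k\,\mathbf n\cdot x)\,\psi\Phi_k\,\frac{\mathbf n}{|\mathbf n|^2}.
\]
Theorem \ref{thm1} gives $t_k=Ck^{-3/10}$.
\end{proof}

Two questions remain open. First, the proof is by contradiction and does not describe the solution at its final time. In particular, it does not decide whether the displacement thickness becomes unbounded. Second, the period enters through \eqref{harnack} and Lemma \ref{poinc}, where it prevents the perturbation from escaping to longer waves. This is no restriction for the Gevrey solution, which is unique. A version of Theorem \ref{thm1} around flows that depend on $x$ would have to exclude such a transfer in another way.

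\end{document}
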